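\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Leb}{Leb}

\title[Exponential bounds for periodic points]
{Exponential bounds for periodic points of almost every map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C35 (Primary); 37C20, 37B20 (Secondary)}
\keywords{Periodic points, prevalence, recurrence, short returns}

\begin{document}

\begin{abstract}
  Let $M$ be a closed manifold and let $1<r<\infty$. We prove that almost
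  every $C^r$ map or diffeomorphism $T$ of $M$, in the sense of prevalence,
  satisfies
  \[
    \#\{x \in M : T^n x = x\} \leq e^{Cn}
  \]
  for some $C$ and all $n$. For finite $r$, this solves a problem of Arnold
  in the form studied by Kaloshin and Hunt, whose bound was
  $\exp(Cn^{1+\delta})$. The proof combines a Borel--Cantelli argument for
  recurrence with a lemma on short returns.

  The method also covers volume-preserving and symplectic diffeomorphisms.
  For almost every real-analytic map, the growth rate is at most the
  topological entropy, with equality for surface diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a smooth map $T$ of a closed manifold $M$ is how fast
the numbers
\[
  P_n(T) = \#\{x \in M : T^n x = x\}
\]
can grow. The identity shows that some maps must be discarded before any bound
is possible. The first general result \cite{AM} dates from 1965.

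\begin{theorem}[Artin--Mazur]
  For a dense set of $C^r$ maps $T \colon M \to M$, the number of isolated
  fixed points of $T^n$ grows at most exponentially.
\end{theorem}

Kaloshin \cite{K99} showed that the periodic points may in addition be taken
hyperbolic. A dense set can be very small, however, and one would like to know
what happens for typical maps. Bowen \cite{Bowen} asked whether
\begin{equation}\label{eq:bowen}
  \limsup_{n\to\infty} \frac1n \log P_n(T) = \htop(T)
\end{equation}
holds generically. In the sense of Baire the answer is no: Kaloshin \cite{K00}
proved that arbitrarily fast growth is generic in Newhouse domains. Arnold
\cite{Arnold} posed the problem of proving that growth is at most exponential
with probability one, and suggested looking at almost every parameter in a
typical family. Here too, `typical' cannot mean Baire generic. Berger
\cite{Berger} found open sets of families in which a generic family has
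arbitrarily fast growth at every parameter. Fast growth is also abundant among
conservative maps \cite{KS, Asaoka}.

Kaloshin and Hunt \cite{KH} formulated Arnold's problem in terms of prevalence
\cite{Christensen, HSY}, the translation invariant notion of `almost every' in
a function space. To apply this notion on a manifold, we embed $M$ in $\R^N$
and let $\pi \colon U \to M$ be the nearest point projection from a bounded
open tubular neighbourhood. We say that a property holds for \emph{almost
every $C^r$ map} if there is a random $g \in C^r(M,\R^N)$, with tight law,
such that for \emph{every} $F \in C^r(M,\R^N)$ the map
\[
  T = \pi \circ (F+g)
\]
has the property almost surely on the event $(F+g)(M) \subset U$. The
diffeomorphisms form an open set of maps, so such a statement includes the
corresponding one for diffeomorphisms.

Let $\gamma_n(T)$ be the least distance from the unit circle to an eigenvalue
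of $DT^n(x)$ with $T^nx=x$. Yomdin \cite{Y85} obtained bounds of the form
$\gamma_n(T) \geq \exp(-Cn^{\kappa})$, with some $\kappa>1$, for a dense set
of maps. The main theorem of \cite{KH} states that for $r>1$ and $\delta>0$, a
prevalent $C^r$ diffeomorphism satisfies
\[
  P_n(T) \leq \exp(Cn^{1+\delta}) \quad\text{and}\quad
  \gamma_n(T) \geq \exp(-Cn^{1+\delta}).
\]
These are the best bounds for prevalent maps of which we are aware.

In this paper we remove the $\delta$. The plan of the proof has a parallel in the
work of Persson and Rodriguez Sponheimer \cite{PRS} on Borel--Cantelli lemmas
for recurrence. In the condition $|T^nx-x|<\eps$, the target moves with $x$.
They freeze $x$ on the cells of an exponentially fine partition, after which
mixing supplies independence. Short returns, for which independence fails, are
set aside and controlled through the geometry of periodic points. In our
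problem the map is random, and independence comes from perturbing it at the
last point of an orbit. Short returns are again the obstruction, since the
perturbation then affects earlier points as well.

For the toral automorphisms in \cite{PRS}, short returns are handled with
Liouville's theorem. Our substitute, and the main new ingredient, is
Lemma~\ref{lem:short}. It says that the very close short returns of an almost
closed orbit occupy a bounded number of scales, because each new scale uses up
an eigenvalue of one fixed matrix. This avoids an induction over the divisors
of $n$, as in \cite{Y85}, which can lose a power at each of $\log n$ steps.
Perturbing the value and the derivative at one point of an orbit is an idea
from \cite{Y85, KH}. Grids of initial points and interpolation polynomials are
used for this purpose in \cite{KH}.

The main theorems need some notation, so we first state three applications.

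\begin{proposition}\label{prop:smooth}
  Let $1<r<\infty$. For almost every $C^r$ map $T$ of $M$ there is a constant
  $C$ such that, for all $n \geq 1$,
  \[
    P_n(T) \leq e^{Cn} \quad\text{and}\quad \gamma_n(T) \geq e^{-Cn}.
  \]
  Given any sequence $\omega(n) \geq 1$ tending to infinity, almost every
  $C^\infty$ map satisfies these bounds with $Cn\omega(n)$ in place of $Cn$.
\end{proposition}

In the next proposition $M$ is a real-analytic submanifold, $F$ is any
real-analytic map, and $g$ is a random entire function.

\begin{proposition}\label{prop:analytic}
  For almost every real-analytic map $T$ of $M$, all periodic points are
  hyperbolic and
  \[
    \limsup_{n\to\infty} \frac1n \log P_n(T) \leq \htop(T).
  \]
  Almost every real-analytic diffeomorphism of a surface satisfies
  \eqref{eq:bowen}.
\end{proposition}

Conservative maps are perturbed by composition rather than by addition.

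\begin{proposition}\label{prop:conservative}
  Let $\dim M \geq 2$, let $r \geq 2$ be an integer, and let $\mathcal{D}$ be
  the group of $C^r$ diffeomorphisms preserving a given smooth volume form or
  symplectic form. There is a random $g \in \mathcal{D}$ such that, for all
  $F_1,F_2 \in \mathcal{D}$, the numbers $P_n(F_1 \circ g \circ F_2)$ are
  almost surely bounded by $e^{Cn}$ for some $C$.
\end{proposition}

\begin{remark}
Some comments on the scope of these results follow.
\begin{enumerate}
  \item Exponential growth occurs on the open set of maps with a horseshoe,
    so the bound $e^{Cn}$ has the right form.
  \item In the class $C^\infty$ we fall short of an exponential bound. The
    law of $g$ depends on $\omega$, and we do not know whether $\omega$ can be
    removed.
  \item By Fubini's theorem, any finite-parameter family of $C^r$ maps,
    $1<r<\infty$, has arbitrarily small perturbations in which growth is at
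    most exponential for almost every parameter.
  \item Proposition~\ref{prop:conservative} says that the exceptional maps
    form a Haar null subset of the Polish group $\mathcal{D}$.
  \item Kaloshin and Hunt pass to a linear space slightly differently, by
    extending the map to a neighbourhood of $M$. Their perturbations are
    analytic for every $r$, whereas ours are chosen to suit $r$. We do not use
    their theorem.
\end{enumerate}
\end{remark}

\subsection{Paper structure}

Section~\ref{sec:results} contains the setting and two theorems.
Theorem~\ref{thm:general} applies to any random map that satisfies a
recurrence estimate, and Theorem~\ref{thm:gauss} applies to Gaussian
perturbations. Both are proved in Section~\ref{sec:proofs}. The lemma on short
returns is proved in Section~\ref{sec:short}, and the three propositions in
Section~\ref{sec:applications}.

\section{Results}\label{sec:results}

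\subsection{Setting and notation}

Throughout, $M \subset \R^N$ is a closed smooth submanifold of dimension $d$,
and $0<\alpha\leq1$. Fix a smooth function $\beta$ with compact support in $U$
that equals $1$ near $M$. We extend each $C^{1+\alpha}$ map
$T \colon M \to M$ to $\R^N$ as $\beta \cdot (T \circ \pi)$, and keep the name
$T$. Thus $DT^n(x)$ is an $N \times N$ matrix. If $T^nx=x \in M$, its
eigenvalues are the usual ones together with zeros. Only points of $M$ are
counted in $P_n(T)$.

We say that $T$ has \emph{size at most $L$}, where $L \geq 3$, if both
$\|DT\|$ and the $\alpha$-H\"older constant of $DT$ are at most $L$ on $\R^N$.
The chain rule then gives
\begin{equation}\label{eq:chain}
  \|DT^k(x)\| \leq L^k, \qquad
  \|DT^k(x)-DT^k(y)\| \leq L^{2k}|x-y|^\alpha .
\end{equation}
We write $x_i = T^ix$. The integer $m$ will bound the lengths of the orbits
under consideration, and we put
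\[
  E = L^m, \qquad b = (12N+7)/\alpha .
\]
Note that $E \geq \max\{3, m, e^m\}$.

Let $\sigma(B)$ be the least singular value of a complex $N \times N$ matrix
$B$. Since $|\det B| \leq \|B\|^{N-1}\sigma(B)$,
\begin{equation}\label{eq:singular}
  \sigma(B) \leq \min_{\lambda \in \spec B} |\lambda|
  \leq \|B\|^{1-1/N} \sigma(B)^{1/N}.
\end{equation}
Let $Z$ be either the unit circle or the set $\{1\}$. The second choice is
meant for conservative maps, whose elliptic points may persist. Define
\[
  Z_m = \{\zeta : \zeta^q \in Z \text{ for some } 1 \leq q \leq m\}, \qquad
  \chi_m(A) = \min_{\zeta \in Z_m} \sigma(A-\zeta I).
\]
The function $\chi_m$ is $1$-Lipschitz, and \eqref{eq:singular} gives
\begin{equation}\label{eq:chi}
  \chi_m(A) \leq \dist(\spec A, Z_m) \leq (1+\|A\|)\,\chi_m(A)^{1/N}.
\end{equation}

Fix a non-decreasing sequence $w$ with $1 \leq w(m) \leq m$. It measures the
cost of a local perturbation, and $w \equiv 1$ in the main application. A pair
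$(m,\rho)$ is \emph{admissible} if $m$ is sufficiently large and
$\exp(-e^m) \leq \rho \leq e^{-m}$. In that case $E \leq \rho^{-\log L}$. The
value of a constant $C$ may change between formulas.

Our Gaussian perturbations have the form
\begin{equation}\label{eq:field}
  g = \sum_{i=1}^\infty \xi_i e_i ,
\end{equation}
where the $e_i \colon \R^N \to \R$ are smooth and the $\xi_i$ are independent
standard Gaussian vectors in $\R^N$. We impose two conditions on the $e_i$.

\begin{assumption}[Regularity]\label{ass:regular}
  The sum $\sum_i \|e_i\|_{C^2(U)}$ is finite.
\end{assumption}

\begin{assumption}[Interpolation]\label{ass:interpolation}
  There is a constant $C$, and for each admissible $(m,\rho)$ an integer $J$,
  with the following property. Let $x \in M$ and $Y \subset M$ satisfy
  $\#Y \leq m$ and $\dist(x,Y) \geq \rho$, and let $(u,v) \in \R \times \R^N$
  be a unit vector. Then some $\varphi = \sum_{i \leq J} c_ie_i$ with
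  $(\sum c_i^2)^{1/2} \leq \rho^{-Cw(m)}$ satisfies
  \[
    \varphi(x)=u, \qquad \nabla\varphi(x)=v, \qquad
    \varphi = 0 \text{ and } \nabla\varphi=0 \text{ on } Y.
  \]
\end{assumption}

If $\sum_i \|e_i\|$ is finite for some norm, then so is
$\sum_i |\xi_i|\,\|e_i\|$ almost surely. In particular,
Assumption~\ref{ass:regular} makes $g$ a $C^2$ map on $U$.

\subsection{Main results}

The hypothesis of the first theorem concerns a single initial point, and only
orbits without short returns. The conclusion concerns all orbits.

\begin{theorem}[General Theorem]\label{thm:general}
  Let $T$ be a random map of $M$ that is defined, and has size at most $L$, on
  an event $\Omega$. Suppose there are $C_0>0$ and $0<a\leq1$ such that
  \begin{multline}\label{eq:recurrence}
    \Prob\bigl( \Omega \cap \{ x_0,\dots,x_{k-1} \text{ are
    $\rho$-separated},\ |x_k-x| \leq \eps, \\
    \chi_m(DT^k(x)) \leq \eps' \} \bigr)
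    \leq \rho^{-C_0w(m)}\, \eps^d\, (\eps')^a
  \end{multline}
  for all admissible $(m,\rho)$, $1 \leq k \leq m$, $x \in M$ and
  $0<\eps\leq\eps'\leq1$. Then almost surely on $\Omega$ there is a constant
  $C$ such that, with
  \[
    \eta_n = \exp\bigl(-Cn\,w(n)^{2N+2}\bigr),
  \]
  the following hold for all $n \geq 1$ and $x \in M$.
  \begin{enumerate}
    \item[(a)] $P_n(T) \leq 1/\eta_n$.
    \item[(b)] If $T^nx=x$, then $\dist(\spec DT^n(x), Z) \geq \eta_n$.
    \item[(c)] If $|T^nx-x| \leq \eta_n$, then $T^n$ has a fixed point in $M$
      within distance $|T^nx-x|/\eta_n$ of $x$.
  \end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:gauss}
  Let $g$ be given by \eqref{eq:field}, and suppose that
  Assumptions~\ref{ass:regular} and \ref{ass:interpolation} hold. Let
  $F \colon M \to \R^N$ be any $C^{1+\alpha}$ map. Almost surely on the event
  $(F+g)(M) \subset U$, the map $T = \pi\circ(F+g)$ satisfies the conclusions
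  of Theorem~\ref{thm:general} with $Z$ the unit circle.
\end{theorem}

\subsection{Lemmas}

Both lemmas are deterministic. In them $T$ has size at most $L$, $x \in M$ and
$1 \leq n \leq m$. The first says that an orbit which nearly repeats every $k$
steps is governed by a single matrix.

\begin{lemma}\label{lem:linear}
  Let $k$ divide $n$, suppose that $|x_{ik}-x| \leq \delta$ for
  $0 \leq i \leq n/k$, and let $A = DT^k(x)$. Then
  \begin{equation}\label{eq:power}
    \|DT^{ik}(x) - A^i\| \leq E^3\delta^\alpha, \qquad 0 \leq i \leq n/k.
  \end{equation}
  If $p,q \geq 1$, $pq \leq n/k$ and $z = x_{pk}-x$, then
  \begin{equation}\label{eq:geometric}
    \Bigl| x_{pqk} - x - \sum_{i=0}^{q-1} A^{ip}z \Bigr|
    \leq E^5\delta^\alpha|z|.
  \end{equation}
\end{lemma}

\begin{proof}
  The matrix $DT^{ik}(x)$ is a product of $i$ matrices $DT^k(x_{lk})$. By
  \eqref{eq:chain}, each has norm at most $L^k$ and differs from $A$ by at
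  most $L^{2k}\delta^\alpha$. Replacing them by $A$ one at a time costs at
  most $iL^{k(i+1)}\delta^\alpha \leq E^3\delta^\alpha$.

  Next, $x_{(i+1)pk}-x_{ipk} = T^{ipk}(x+z)-T^{ipk}(x)$ and $|z| \leq \delta$.
  By \eqref{eq:chain} and \eqref{eq:power}, this vector differs from $A^{ip}z$
  by at most $(E^2+E^3)\delta^\alpha|z|$. Summing over $0 \leq i<q$ gives
  \eqref{eq:geometric}.
\end{proof}

The second lemma finds a loop in the orbit that closes up much more accurately
than it returns to itself along the way. It is essential that the number of
scales does not depend on $n$.

\begin{lemma}[Short returns]\label{lem:short}
  Let $\rho_0,\dots,\rho_{2N+2}$ be positive numbers with
  $\rho_0 \leq E^{-b}$ and $\rho_{j+1} \leq E^{-b}\rho_j$. If
  $|x_n-x| \leq \rho_{2N+2}$, then there are $0 \leq j \leq 2N$ and a divisor
  $k$ of $n$ such that
  \begin{enumerate}
    \item[(i)] the points $x_0,\dots,x_{k-1}$ are $E^{-2}\rho_j$-separated,
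    \item[(ii)] $|x_{ik}-x| \leq E\rho_{j+1}$ for $0 \leq i \leq n/k$.
  \end{enumerate}
\end{lemma}

\section{Proof of Main Theorems}\label{sec:proofs}

\subsection{Proof of the general theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  Put $c = (2C_0+2)/(a\alpha)$, so that $c \geq 2$. For each $m$ define
  \[
    \rho_0 = E^{-b}, \qquad \eps_j = \rho_j^{\,cw(m)}, \qquad
    \rho_{j+1} = (\eps_j/E)^b .
  \]
  These numbers satisfy the conditions of Lemma~\ref{lem:short}. Since
  $\rho_{j+1} \geq \rho_j^{\,b(c+1)w(m)}$, we have
  \begin{equation}\label{eq:lastscale}
    \rho_{2N+2} \geq \exp\bigl(-Cm\,w(m)^{2N+2}\bigr).
  \end{equation}
  As $w(m) \leq m$, the pairs $(m,\rho_j^2)$ with $j \leq 2N$ are admissible
  for large $m$.

  We first deal with orbits that have no short returns. For $k \leq m$ and
  $j \leq 2N$, let $R_{k,j}$ be the set of $y \in M$ such that
  $y_0,\dots,y_{k-1}$ are $E^{-2}\rho_j$-separated,
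  \[
    |y_k-y| \leq \eps_j \quad\text{and}\quad \chi_m(DT^k(y)) \leq \eps_j .
  \]
  Partition $M$ into at most $C\eps_j^{-d}$ sets of diameter at most $\eps_j$,
  and mark a point in each. Suppose that $y \in R_{k,j}$, and let $x$ be the
  marked point of its cell. By \eqref{eq:chain},
  \[
    |x_k-x| \leq E^2\eps_j, \qquad
    \chi_m(DT^k(x)) \leq E^3\eps_j^\alpha \leq 1,
  \]
  and $x_0,\dots,x_{k-1}$ are separated by at least
  $E^{-2}\rho_j - 2E\eps_j \geq \rho_j^2$. By \eqref{eq:recurrence}, the
  probability that $\Omega$ occurs and some marked point has these properties
  is at most
  \[
    C\eps_j^{-d}\,\rho_j^{-2C_0w(m)} (E^2\eps_j)^d (E^3\eps_j^\alpha)^a
    \leq CE^{2d+3}\rho_j^{2w(m)} \leq C\rho_j \leq Ce^{-m}.
  \]
  This is summable over $m$, $k \leq m$ and $j \leq 2N$. By the
  Borel--Cantelli lemma, almost surely on $\Omega$ there is an $m_0$ such that
  all the sets $R_{k,j}$ are empty when $m \geq m_0$.

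  We now allow short returns. Let $m \geq m_0$ and $n \leq m$, and suppose
  that $|x_n-x| \leq \rho_{2N+2}$. Take $j$ and $k$ from
  Lemma~\ref{lem:short}, and put $A = DT^k(x)$ and $q = n/k$. Then
  $|x_k-x| \leq E\rho_{j+1} \leq \eps_j$. Since $x \notin R_{k,j}$, we have
  $\chi_m(A)>\eps_j$. By \eqref{eq:chi}, every eigenvalue $\lambda$ of $A$ is
  at distance more than $\eps_j$ from $Z_m$. If $|\lambda^q-\zeta| \leq
  \eps_j/2$ for some $\zeta \in Z$, then $\lambda$ would be within $\eps_j$ of
  a $q$th root of $\zeta$. Hence $\dist(\spec A^q,Z) \geq \eps_j/2$, and
  \eqref{eq:chi} gives
  \[
    \chi_1(A^q) \geq (\eps_j/E^2)^N .
  \]
  On the other hand, \eqref{eq:power} shows that
  \[
    \|DT^n(x)-A^q\| \leq E^4\rho_{j+1}^\alpha = E^4(\eps_j/E)^{12N+7}
    \leq \tfrac12(\eps_j/E^2)^N .
  \]
  Therefore $\chi_1(DT^n(x)) \geq \frac12(\eps_j/E^2)^N \geq \rho_{2N+2}$.

  Take $m = \max\{n,m_0\}$ and use \eqref{eq:lastscale}. For a large enough
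  $C_1$, the numbers $\theta_n = \exp(-C_1nw(n)^{2N+2})$ then satisfy
  \begin{equation}\label{eq:key}
    |T^nx-x| \leq \theta_n \quad\Longrightarrow\quad
    \chi_1(DT^n(x)) \geq \theta_n
  \end{equation}
  for all $n \geq 1$ and $x \in M$. Together with \eqref{eq:chi}, this
  proves~(b).

  Let $r_n = (\theta_n/(2L^{2n}))^{1/\alpha}$. Increasing $C_1$, we may assume
  that $\beta=1$ within distance $r_n$ of $M$. Suppose that
  $\tau = |T^nx-x| \leq \theta_nr_n/2$. By \eqref{eq:chain} and
  \eqref{eq:key}, the map
  \[
    y \mapsto y - (DT^n(x)-I)^{-1}(T^ny-y)
  \]
  is $\frac12$-Lipschitz on the closed ball of radius $r_n$ about $x$, and it
  moves $x$ by at most $\tau/\theta_n \leq r_n/2$. So $T^n$ has exactly one
  fixed point $p$ in this ball, and $|p-x| \leq 2\tau/\theta_n$. Since
  $\beta(p)=1$, we have $Tp \in M$ and hence $p \in M$. This proves~(c).
  Taking $\tau=0$ shows that the fixed points of $T^n$ in $M$ are
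  $r_n$-separated. Thus $P_n(T) \leq Cr_n^{-d}$, which is~(a).
\end{proof}

\subsection{Proof of the theorem on Gaussian perturbations}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
  Extend $F$ to $U$ as $F \circ \pi$. For an integer $L \geq 3$, let $U_L$ be
  the compact set of points at distance at least $1/L$ from
  $\R^N \setminus U$. Let $\Omega_L$ be the event that
  $(F+g)(M) \subset U_L$, that $\|D(F+g)\| \leq L$ on $M$, and that $T$ has
  size at most $L$. Up to a null set, the union of these events is the event
  $(F+g)(M) \subset U$. It is therefore enough to verify
  \eqref{eq:recurrence} for each $\Omega_L$. Constants may now depend on $L$.

  Fix $m$, $\rho$, $k$, $x$, $\eps$ and $\eps'$ as in
  Theorem~\ref{thm:general}. Extend $\pi$ outside $U$ by a constant in $M$, so
  that
  \[
    x_0=x, \qquad z_i = (F+g)(x_i), \qquad W_i = D(F+g)(x_i), \qquad
    x_{i+1}=\pi(z_i)
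  \]
  are defined almost surely. Take $J$ from
  Assumption~\ref{ass:interpolation}, and let $\mathcal{F}$ be the
  $\sigma$-algebra generated by $(\xi_i)_{i>J}$ and the pairs $(z_i,W_i)$ with
  $i \leq k-2$. The points $x_0,\dots,x_{k-1}$ are $\mathcal{F}$-measurable.

  We first find the conditional law of $\xi = (\xi_1,\dots,\xi_J)$. Fix
  $(\xi_i)_{i>J}$ and reveal the pairs $(z_i,W_i)$ in order. At each step
  $x_i$ is already known, so the next pair is a known affine function of
  $\xi$. Conditioning a standard Gaussian vector on an affine function gives a
  standard Gaussian vector on an affine subspace. By induction, given
  $\mathcal{F}$, the vector $\xi$ is a translate of a standard Gaussian vector
  on
  \[
    H = \Bigl\{ c \in (\R^N)^J : \sum_{i \leq J} c_ie_i
    \text{ and its derivative vanish at } x_0,\dots,x_{k-2} \Bigr\}.
  \]
  Suppose that $x_0,\dots,x_{k-1}$ are $\rho$-separated. Apply
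  Assumption~\ref{ass:interpolation} to each of the $N$ components. It shows
  that the linear map sending $c \in H$ to the value and derivative of
  $\sum c_ie_i$ at $x_{k-1}$ has a right inverse of norm at most
  $\Lambda = \rho^{-Cw(m)}$. The conditional covariance of
  $(z_{k-1},W_{k-1})$ is therefore at least $\Lambda^{-2}I$, and its
  conditional density is at most $\Lambda^{N(N+1)}$.

  On $\Omega_L$ we have $DT(x_i) = D\pi(z_i)W_iD\pi(x_i)$. Hence there is an
  $\mathcal{F}$-measurable matrix $Q$ with $\|Q\| \leq E$ such that
  \[
    DT^k(x) = D\pi(z_{k-1})\,W_{k-1}\,Q \quad\text{on } \Omega_L .
  \]
  The event in \eqref{eq:recurrence} thus forces $(z_{k-1},W_{k-1})$ into
  \[
    S = \{(z,W) : z \in U_L,\ |\pi(z)-x| \leq \eps,\ \|W\| \leq L,\
    \chi_m(D\pi(z)WQ) \leq \eps'\}.
  \]
  Since $\pi$ is a submersion, the possible $z$ have measure at most
  $C\eps^d$. Fix $z$ and write $W = tW'$ with $\|W'\|=1$ and $0<t\leq L$. If
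  $(z,W) \in S$, then by \eqref{eq:chi} some eigenvalue $\lambda$ of
  $D\pi(z)W'Q$ satisfies
  \[
    \bigl|t|\lambda|-1\bigr| \leq \theta, \qquad
    \text{where } \theta = CE(\eps')^{1/N}.
  \]
  When $\theta \leq 1/2$, these $t$ have measure at most $4N\theta$ with
  respect to $dt/t$. Integration in polar coordinates shows that the possible
  $W$ have measure at most $C\theta$, and this is trivially true when
  $\theta>1/2$. The probability in \eqref{eq:recurrence} is therefore at most
  \[
    C\Lambda^{N(N+1)} E\, \eps^d (\eps')^{1/N}.
  \]
  As $E \leq \rho^{-\log L}$, this gives \eqref{eq:recurrence} with $a=1/N$.
\end{proof}

\section{Proof of Lemma~\ref{lem:short}}\label{sec:short}

At each scale we record the times after which the orbit nearly repeats. They
generate a subgroup of $\Z/n\Z$. We show that this subgroup cannot shrink at
every scale.

\begin{proof}[Proof of Lemma~\ref{lem:short}]
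  Let $(y_i)_{i \in \Z}$ be the $n$-periodic sequence with $y_i=x_i$ for
  $0 \leq i<n$. For $s \in \Z/n\Z$ put
  \[
    \Delta(s) = \max_i |y_{i+s}-y_i| .
  \]
  Then $\Delta(s+s') \leq \Delta(s)+\Delta(s')$. We have $y_{i+1}=Ty_i$ except
  once in each period, where the error is at most $\rho_{2N+2}$. Following a
  pair of points for fewer than $n$ steps gives, for every $i$,
  \[
    \Delta(s) \leq E\bigl(|y_{i+s}-y_i| + 2\rho_{2N+2}\bigr).
  \]
  Consequently, for $j \leq 2N+1$,
  \begin{equation}\label{eq:apart}
    \Delta(s)>\rho_j \quad\Longrightarrow\quad
    |y_{i+s}-y_i| \geq E^{-2}\rho_j \text{ for all } i.
  \end{equation}

  Let $H_j$ be the subgroup generated by $\{s : \Delta(s) \leq \rho_j\}$.
  Write $H_j = k_j\Z/n\Z$, where $k_j$ is a positive divisor of $n$. Then
  $k_j$ divides $k_{j+1}$. Each element of $H_j$ is a sum of fewer than $n$
  generators, so $\Delta \leq n\rho_j$ on $H_j$. Together with
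  $|x_n-x| \leq \rho_j$, this gives
  \begin{equation}\label{eq:close}
    |x_{ik_j}-x| \leq E\rho_j, \qquad 0 \leq i \leq n/k_j .
  \end{equation}
  If $k_j=k_{j+1}$ for some $j \leq 2N$, we take $k=k_j$. None of
  $1,\dots,k-1$ lies in $H_j$, so (i) follows from \eqref{eq:apart}, while
  (ii) is \eqref{eq:close} for $j+1$.

  Suppose instead that $k_j<k_{j+1}$ for all $j \leq 2N$. We derive a
  contradiction. Put
  \[
    A = DT^{k_0}(x), \qquad p_t = k_{2t}/k_0, \qquad q_t = p_{t+1}/p_t,
  \]
  and for $0 \leq t \leq N$ consider the polynomial
  \[
    S_t(\lambda) = \sum_{i=0}^{q_t-1} \lambda^{ip_t}.
  \]
  Fix $t$ and let $z = x_{k_{2t}}-x$. Since $k_{2t}<n$ and
  $k_{2t} \notin H_{2t+1}$, the estimates \eqref{eq:apart} and
  \eqref{eq:close} give
  \[
    |z| \geq E^{-2}\rho_{2t+1}, \qquad
    |x_{k_{2t+2}}-x| \leq E\rho_{2t+2} \leq E^{3-b}|z| .
  \]
  Now apply \eqref{eq:geometric} with $k=k_0$, $\delta=E\rho_0$, $p=p_t$ and
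  $q=q_t$. We obtain
  \[
    |S_t(A)z| \leq (E^{3-b}+E^{6-\alpha b})|z| \leq E^{-12N}|z| .
  \]
  Since $\|S_t(A)\| \leq E^2$, it follows from \eqref{eq:singular} that
  $S_t(A)$ has an eigenvalue of modulus at most $E^{-10}$. So $A$ has an
  eigenvalue $\lambda_t$ with
  \begin{equation}\label{eq:resonance}
    |S_t(\lambda_t)| \leq E^{-10}.
  \end{equation}

  There are $N+1$ values of $t$ and at most $N$ eigenvalues. Hence
  $\lambda_t=\lambda_{t'}=\lambda$ for some $t<t'$. Note that
  $|\lambda|^i \leq E$ for $0 \leq i \leq n/k_0$. By \eqref{eq:resonance},
  \[
    |\lambda^{p_{t+1}}-1| = |\lambda^{p_t}-1|\,|S_t(\lambda)| \leq E^{-8}.
  \]
  If $0 \leq l \leq n/k_0$ is a multiple of $p_{t+1}$, then $\lambda^l-1$ is
  $\lambda^{p_{t+1}}-1$ times a sum of at most $E$ terms of modulus at most
  $E$. Thus $|\lambda^l-1| \leq E^{-6} \leq 1/2$. Every exponent in $S_{t'}$
  is such a multiple, because $p_{t+1}$ divides $p_{t'}$. Each term of
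  $S_{t'}(\lambda)$ therefore has real part at least $1/2$, which contradicts
  \eqref{eq:resonance} for $t'$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Smooth maps}

Here the $e_i$ are bump functions at all dyadic scales.

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
  For finite $r$, take $\alpha=\min\{r-1,1\}$, $w \equiv 1$ and
  $s_l = \lceil r\rceil+N+2$. For $r=\infty$, take $\alpha=1$,
  \[
    w(n) = \min\Bigl\{n,\ \inf_{i \geq n}\omega(i)^{1/(2N+2)}\Bigr\}
    \quad\text{and}\quad
    s_l = w\bigl(1+\lfloor\tfrac12\log l\rfloor\bigr).
  \]
  In the second case $s_l \to \infty$.

  Let $\psi$ be a smooth function on $\R^N$ with $\psi(y)=1$ for
  $|y| \leq \sqrt N$ and $\psi(y)=0$ for $|y| \geq 2\sqrt N$. Let $(e_i)$
  enumerate the functions
  \[
    y \mapsto 2^{-ls_l}\,(\ell\psi)\bigl(2^l(y-p)\bigr).
  \]
  Here $l \geq 1$, the point $p \in 2^{-l}\Z^N$ is within distance
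  $\sqrt N2^{-l}$ of $M$, and $\ell$ is the constant $1$ or a coordinate
  function. There are $O(2^{lN})$ functions of level $l$, and each has $C^q$
  norm $O_q(2^{l(q-s_l)})$. Hence Assumption~\ref{ass:regular} holds, and
  \eqref{eq:field} converges almost surely in $C^{\lceil r\rceil+1}$ or in
  $C^\infty$, respectively. These spaces are Polish, so the law of $g$ is
  tight.

  To check Assumption~\ref{ass:interpolation}, let $l$ be minimal with
  $3\sqrt N2^{-l} \leq \rho$, and let $p$ be a point of $2^{-l}\Z^N$ nearest
  to $x$. The function
  \[
    \varphi(y) = \bigl(u+v\cdot(y-x)\bigr)\,\psi\bigl(2^l(y-p)\bigr)
  \]
  has the required value and gradient at $x$, and vanishes near $Y$. It is a
  combination of $N+1$ functions of level $l$ with coefficients
  $O(2^{ls_l})$. We have $2^l \leq C/\rho$, and $l<e^{2m}$ for admissible
  $(m,\rho)$. Thus $s_l \leq Cw(m)$ in both cases, and the assumption holds.
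  The proposition now follows from Theorem~\ref{thm:gauss}.
\end{proof}

\subsection{Real-analytic maps}

Polynomial perturbations give only a weak bound on hyperbolicity. This is
enough, because the number of non-degenerate zeros of a holomorphic map depends
very little on how degenerate they are allowed to be. The following lemma is a
standard use of polynomial approximation, in the spirit of \cite{Y85, Y87}.

\begin{lemma}\label{lem:zeros}
  Let $\Phi$ be a holomorphic map from the unit ball of $\C^K$ to $\C^K$ with
  $|\Phi| \leq B$, and let $H \geq 2$. The number of zeros $u$ with
  $|u| \leq 1/4$ and $\|D\Phi(u)^{-1}\| \leq H$ is at most $C(\log H)^K$,
  where $C$ depends only on $K$ and $B$.
\end{lemma}

\begin{proof}
  By Cauchy's estimates, the second derivatives of $\Phi$ are bounded on the
  ball of radius $1/2$. Let $s=c/H$ with $c=c(K,B)$ small. At each of the
  zeros in question, $|\Phi(u+v)| \geq |v|/(2H)$ for $|v| \leq 2s$. So the
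  balls of radius $s$ about these zeros are disjoint, and
  $|\Phi| \geq s/(2H)$ on their boundaries.

  On the ball of radius $1/2$, the Taylor polynomial of $\Phi$ of degree $p$
  differs from $\Phi$ by at most $B2^{-p}$. This is less than $s/(2H)$ for
  some $p=O(\log H)$. By Rouch\'e's theorem in several variables, the Taylor
  polynomial then has exactly one zero in each small ball. By B\'ezout's
  theorem it has at most $p^K$ isolated zeros.
\end{proof}

We also need Yomdin's reparametrisation theorem \cite{Y87, Gromov}, in the
form used by Buzzi \cite{Buzzi}. Burguet \cite{Burguet} has used this theory
to count the periodic points of surface diffeomorphisms whose Lyapunov
exponents stay away from zero.

\begin{lemma}[Yomdin]\label{lem:yomdin}
  Let $T \colon M \to M$ be $C^\infty$ and let $\theta>0$. There are
  $\delta,C>0$ such that, for all $x$ and $n$, the set
  $\{y \in M : |T^iy-T^ix|<\delta \text{ for } 0 \leq i \leq n\}$ is covered
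  by the images of at most $Ce^{\theta n}$ maps $\phi \colon [0,1]^d \to M$
  for which $T^i \circ \phi$ is $1$-Lipschitz for $0 \leq i \leq n$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:analytic}]
  Let $(e_i)$ enumerate the monomials $y^\kappa/|\kappa|!$, where $\kappa$ is
  a multi-index. Then Assumption~\ref{ass:regular} holds and $g$ is almost
  surely entire. For Assumption~\ref{ass:interpolation}, take
  \[
    Q(y) = \prod_{y' \in Y} \frac{|y-y'|^2}{|x-y'|^2}, \qquad
    \varphi(y) = Q(y)\bigl(u+(v-u\nabla Q(x))\cdot(y-x)\bigr).
  \]
  This polynomial has the required values and gradients. Its degree is at most
  $2m+1$, and the moduli of its coefficients sum to at most $\rho^{-Cm}$. Also
  $(2m+1)! \leq \rho^{-Cm}$, since $\rho \leq e^{-m}$. So the assumption holds
  with $w(m)=m$. By Theorem~\ref{thm:gauss} and \eqref{eq:singular}, almost
  surely all periodic points are hyperbolic and
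  \begin{equation}\label{eq:weak}
    \|(DT^n(y)-I)^{-1}\| \leq \exp(Cn^{2N+3})
    \quad\text{whenever } T^ny=y \in M.
  \end{equation}

  Fix such a $T$ and let $\theta>0$. By Lemma~\ref{lem:yomdin} and the
  definition of entropy, $M$ is covered by the images of at most
  $Ce^{(\htop(T)+2\theta)n}$ maps $\phi$ as in that lemma. Subdividing the
  cubes, we cover $M$ by at most $Ce^{(\htop(T)+(d+2)\theta)n}$ sets $V$ such
  that $T^iV$ has diameter at most $e^{-\theta n}$ for $0 \leq i \leq n$. We
  claim that the number of fixed points of $T^n$ in each $V$ is bounded by a
  polynomial in $n$. As $\theta$ is arbitrary, the claim implies the
  inequality in the proposition.

  For some $r_0$ and $L$, the map $T\circ\pi$ extends holomorphically to the
  complex $r_0$-neighbourhood of $M$, with derivative bounded by $L$. For
  large $n$, choose $0=t_0<\dots<t_q=n$, with $q$ independent of $n$, such
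  that $L^{t_{i+1}-t_i} \leq e^{\theta n/2}$. Put $R=r_0e^{-\theta n/2}$.
  Suppose that $V$ contains a fixed point $x$ of $T^n$, and define
  \[
    \Phi(u_0,\dots,u_{q-1}) =
    \bigl( T^{t_{i+1}-t_i}(x_{t_i}+Ru_i) - x_{t_{i+1}} - Ru_{i+1}
    \bigr)_{0 \leq i<q},
  \]
  where $u_q=u_0$. This map is holomorphic on the unit ball of $\C^{qN}$, and
  is bounded there independently of $n$.

  Each fixed point $y \in V$ of $T^n$ gives its own zero
  $u_i=(y_{t_i}-x_{t_i})/R$, and $|u| \leq 1/4$ for large $n$. In the linear
  system $D\Phi(u)v=v'$, eliminating $v_1,\dots,v_{q-1}$ leaves
  $|(DT^n(y)-I)v_0| \leq e^{Cn}|v'|$ and $|v| \leq e^{Cn}(|v_0|+|v'|)$. So
  \eqref{eq:weak} gives $\|D\Phi(u)^{-1}\| \leq \exp(Cn^{2N+3})$, and the
  claim follows from Lemma~\ref{lem:zeros}.

  Finally, Katok \cite{Katok} proved that
  $\limsup_n \frac1n\log P_n(T) \geq \htop(T)$ for every $C^{1+\alpha}$
  diffeomorphism of a closed surface. This gives \eqref{eq:bowen}.
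\end{proof}

\subsection{Volume-preserving and symplectic diffeomorphisms}

Let $G$ be $\mathrm{SL}_d(\R)$ or the symplectic group of $\R^d$, according to
the form, and let $\mathfrak{g}$ be its Lie algebra. We can no longer multiply
the derivative by a scalar, and use the following estimate instead.

\begin{lemma}\label{lem:group}
  There are $c_0,a,C>0$ such that, for all $Q \in G$, $|\zeta|=1$ and $t>0$,
  \[
    \Leb\{X \in \mathfrak{g} : |X| < c_0,\ |\det(e^XQ-\zeta I)| \leq t\}
    \leq C\|Q\|^Ct^a .
  \]
\end{lemma}

\begin{proof}
  Let $\mathcal{V}$ be the space of restrictions to $G$ of real polynomials of
  degree at most $2d$ in the matrix entries. The functions $X \mapsto P(e^X)$
  with $P \in \mathcal{V}$ form a finite-dimensional space of analytic
  functions. For such a space, \cite[Proposition~3.4]{KM} gives $c_0,a',C>0$
  such that, for $P \neq 0$,
  \[
    \Leb\{|X|<c_0 : |P(e^X)| \leq t\} \leq C(t/\|P\|)^{a'},
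    \qquad \|P\| = \sup_{|X|<c_0}|P(e^X)| .
  \]
  Since $G$ is connected, $\|\cdot\|$ is a norm on $\mathcal{V}$. Hence
  $|P(S)| \leq C\|S\|^{2d}\|P\|$ for all $S \in G$.

  Take $P(S)=|\det(SQ-\zeta I)|^2$, and fix $S_0 \in G$ with no eigenvalue on
  the unit circle. Then $P(S_0Q^{-1})$ is bounded below by a positive
  constant, and $\|Q^{-1}\| \leq \|Q\|^{d-1}$. Thus
  $\|P\| \geq C^{-1}\|Q\|^{-2d(d-1)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conservative}]
  We start with a local model. For $v \in \R^d$ and $X \in \mathfrak{g}$, the
  vector fields $y \mapsto v$ and $y \mapsto Xy$ preserve the standard form.
  Cut off their Hamiltonians or, in the volume case, their primitive
  $(d-2)$-forms. This gives form-preserving fields that depend linearly on
  $(v,X)$, are unchanged for $|y| \leq 2\sqrt d$, and vanish for
  $|y| \geq 3\sqrt d$. Let $h_{v,X}$ be obtained by following the second field
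  and then the first, each for unit time. After decreasing $c_0$, we have
  \[
    h_{v,X}(y) = e^Xy+v \quad\text{for } |y| \leq \sqrt d
    \text{ and } |v|,|X| < c_0 .
  \]

  Cover $M$ by finitely many compact sets, each inside a chart in which the
  form is standard. For each chart, each large $l$, and each
  $p \in 2^{-l}\Z^d$ within distance $\sqrt d\,2^{-l}$ of the compact set,
  consider the diffeomorphism
  \[
    y \mapsto p + 2^{-l}h_{v,X}\bigl(2^l(y-p)\bigr).
  \]
  Choose all the parameters $v$ and $X$ independently and uniformly from the
  balls of radius $c_02^{-l(r+d+1)}$. We call the ball of radius
  $\sqrt d\,2^{-l}$ about $p$ the \emph{core} of this map, and the ball three
  times as large its \emph{domain}. Enumerate the maps as $h_1,h_2,\dots$.

  There are $O(2^{ld})$ maps of level $l$, and their vector fields have
  $C^{r+1}$ norm $O(2^{-l(d+1)})$. Hence
  $g = \dots \circ h_2 \circ h_1$ is the flow of a time-dependent field with
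  integrable $C^{r+1}$ norm, and $g \in \mathcal{D}$. For the same reason, in
  each factorisation $g = g_+ \circ h_i \circ g_-$ into later and earlier
  maps, $g_\pm$ and their inverses have uniformly bounded $C^2$ norms.

  The map $F_1 \circ g \circ F_2$ is conjugate to $T = g \circ F$, where
  $F = F_2 \circ F_1$. With $\alpha=1$, the size of $T$ is bounded by a
  non-random $L$. By Theorem~\ref{thm:general}, it remains to verify
  \eqref{eq:recurrence} with $Z=\{1\}$ and $w \equiv 1$. We may assume that
  $\eps<\rho^2$, since otherwise the estimate is trivial for
  $C_0 \geq 2d+2$.

  Choose $l$ with $c\rho/2<2^{-l}\leq c\rho$, where $c$ is a small constant.
  Suppose that the event in \eqref{eq:recurrence} occurs. We claim that for
  some $h_i$ of level $l$, the point $y=g_-F(x_{k-1})$ lies in the core of
  $h_i$, while $g_-F(x_j)$ lies outside its domain for $j<k-1$. To see this,
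  take the enumeration to be in order of increasing level. The maps of level
  $l$ together move any point by $O(2^{ld}2^{-l}2^{-l(r+d+1)})=o(2^{-l})$. So,
  for these $h_i$, the point $g_-F(x_{k-1})$ is independent of $i$ up to
  $o(2^{-l})$. Since the cores of half the radius cover $M$, it lies in the
  core of $h_i$ for some $i$. The other points avoid the domain because
  $g_-F$ is uniformly bi-Lipschitz and $c$ is small. There are $O(\rho^{-d})$
  choices of $i$, so it is enough to treat one of them.

  Fix all parameters except the pair $(v,X)$ belonging to $h_i$. On the event
  just described, $x_0,\dots,x_{k-1}$ and $DT^{k-1}(x)$ are the same as they
  would be for $(v,X)=0$. Thus $y$ is fixed, and so is the derivative
  $B \colon T_xM \to \R^d$ of $g_-FT^{k-1}$ at $x$, read in the chart. We have
  \[
    x_k = g_+\bigl(p+e^X(y-p)+2^{-l}v\bigr).
  \]
  For each $X$, the condition $|x_k-x| \leq \eps$ therefore confines $v$ to a
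  set of measure at most $C(2^l\eps)^d$. It also places $g_+^{-1}(x)$ in the
  chart. Let $A \colon \R^d \to T_xM$ be the derivative of $g_+$ at that
  point. It does not depend on $(v,X)$, and
  \[
    \|DT^k(x) - Ae^XB\,D\pi(x)\| \leq CE\eps .
  \]
  The matrix $Q=BA$ belongs to $G$, and $\|Q\| \leq CE$. The eigenvalues of
  $Ae^XB\,D\pi(x)$ are those of $e^XQ$ together with zeros. Since
  $\eps \leq \eps'$, the condition $\chi_m(DT^k(x)) \leq \eps'$ implies that
  \[
    |\det(e^XQ-\zeta I)| \leq CE^N\eps'
  \]
  for one of the at most $m^2$ points $\zeta \in Z_m$. By
  Lemma~\ref{lem:group}, this confines $X$ to a set of measure at most
  $Cm^2E^C(\eps')^a$, where we may take $a \leq 1$. The density of $(v,X)$ is
  at most $\rho^{-C}$, and so are $m$, $E$ and $2^l$. Fubini's theorem now
  gives \eqref{eq:recurrence}.
\end{proof}

\end{document}
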